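# $(G,\mu)$-windows and displays without the nilpotence condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bültel and Hedayatzadeh proved that adjoint nilpotent $(G,\mu)$-windows are equivalent to adjoint nilpotent $(G,\mu)$-displays. We remove the nilpotence condition: over the universal frames, all windows are equivalent to sheared displays, which agree with displays on the nilpotent locus. The equivalence extends to all $p$-nilpotent base rings and all truncation levels, for every prime $p$, as conjectured by Drinfeld. We also show that the nilpotent equivalence needs neither divided powers nor torsion-freeness.

## 1. Introduction

Fix a finite field $k_0$ of characteristic $p$ and put $\Lambda=W(k_0)$. Fix a smooth affine group scheme $G$ over $\mathbb Z_p$ and a cocharacter $\mu$ of $G_\Lambda$ whose weights on $\operatorname{Lie}G$ are $\ge -1$. Stacks are fpqc stacks on $p$-nilpotent $\Lambda$-algebras, with the usual cardinality cutoff. For a stack $Z$ and a $p$-complete ring $R$, put $Z(R)=\lim Z(R/p^m)$. Let $\mathrm{Disp}$ be the stack of $(G,\mu)$-displays.

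### Known results

A *PD frame* $(A,\mathfrak a,\sigma)$ is a $p$-complete torsion-free $\Lambda$-algebra with a closed divided power ideal and a Frobenius lift. The main theorem of [BH], due to Zink [Z1] for $\mathrm{GL}_h$, says that the natural functor
$$\mathrm{Win}(A)\to\mathrm{Disp}(A/\mathfrak a)$$
is an equivalence on **adjoint nilpotent** objects. (Unlike [BH], we do not include nilpotence in the word "window".) The condition excludes, for example, the $p$-divisible group of an ordinary elliptic curve. Later progress is as follows.

* Bartling [Ba] compared adjoint nilpotent displays over perfectoid rings with windows over $A_{\rm inf}$, for $p\geq3$.
* Gardner and Madapusi [GM] constructed smooth formal stacks $\mathrm{BT}_n=\mathrm{BT}_n^{G,\mu}$. For $R$ quasiregular semiperfectoid (*qrsp*), $\mathrm{BT}_\infty(R)$ is the groupoid of all windows over the initial prism $\Delta_R$. On the adjoint nilpotent locus they recover displays.
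* Madapusi and Mondal [MM] gave criteria for classifying finite flat group schemes by windows. They classify the connected ones over $A/I$ for any $p$-torsion-free prism $(A,I)$.
* In general displays lose information: modulo $p$, $\mathrm{BT}_n$ is a gerbe over truncated displays (Lau [L2]). Drinfeld [D1, Conjecture D.8.4], [D2] conjectured that nothing is lost if $W$ is replaced by the sheared Witt vectors ${}^sW$.
* Hoff and Lau [HL] proved that sheared displays classify $p$-divisible groups. With [GM], this settles the case $G=\mathrm{GL}_h$, $n=\infty$. They record the general comparison as a conjecture.

### Results

The stack $\mathrm{sDisp}$ of sheared $(G,\mu)$-displays is defined in §3, and its truncations $\mathrm{sDisp}_n$ in §6.

**Theorem A.** *The following hold for every $p$ and every $(G,\mu)$.*

1. *For every qrsp $\Lambda$-algebra $R$ there is a natural equivalence $\mathrm{Win}(\Delta_R)\simeq\mathrm{sDisp}(R)$, with no nilpotence condition. If $pR=0$, then $\Delta_R=A_{\rm cris}(R)$ is a PD frame, and the composite with $\mathrm{sDisp}\to\mathrm{Disp}$ is the functor of [BH].*
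2. *These equivalences extend to an isomorphism of stacks $\mathrm{BT}_\infty\simeq\mathrm{sDisp}$. Moreover $\mathrm{BT}_n\simeq\mathrm{sDisp}_n$ for all $n\ge1$.*
3. *The map $\mathrm{sDisp}\to\mathrm{Disp}$ is an isomorphism over the adjoint nilpotent locus.*

By (3), the nilpotent part of (1) is the theorem of [BH] for these frames. Part (2) is Drinfeld's conjecture, in the setting of [GM] where $\mu$ is a cocharacter of $G_\Lambda$.

One cannot allow an arbitrary frame in (1), because non-nilpotent windows depend on the frame (Example 3). Nilpotent windows do not. The terms in the next statement are defined in §2.

**Theorem B.** *Every morphism of complete frames $S\to S'$ with $S/I\cong S'/I'$, surjective or not, induces an equivalence on adjoint nilpotent banal windows. Hence the theorem of [BH] holds both for PD frames and for all oriented bounded prisms, with or without $p$-torsion.*

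Theorem A is the main new result. Theorem B overlaps with [MM], which uses derived methods; our proof is elementary.

**Credit for methods.** Lemmas 1 and 2 are variants of results of Lau [L1], the second going back to Zink [Z2]. The map $A_{\rm cris}(R)\to{}^sW(R)$ appears in [HL], and Proposition 8 is close to the methods of [HL] and [L2]. The prismatic version of this map is suggested in [HL], which also uses a Rim–Schlessinger condition to leave characteristic $p$. Step 3 of §5 adapts Mathew's criterion for left Kan extension [E+, Appendix A]. The main external inputs are stated below as (S1)–(S5), (P1)–(P3) and (G1)–(G2).

## 2. Frames and windows

"Complete" includes separated. For an ideal $\mathfrak c\subset S$ put $G(\mathfrak c)=\ker(G(S)\to G(S/\mathfrak c))$. By *Hensel's lemma* we mean that points of smooth affine schemes lift along surjections with henselian kernel. Such surjections are closed under composition, and subideals of henselian ideals are henselian. A derived $p$-complete ring is henselian along $\sqrt{(p)}$.

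Grade $\mathcal O=\mathcal O(G_\Lambda)$ by putting $a\in\mathcal O_n$ when $a(\mu(z)g\mu(z)^{-1})=z^{-n}a(g)$. Let $P$ be the smooth subgroup cut out by $\mathcal O_{>0}$. By [BH, §2.3] there is a homomorphism $e:\mathbb G_a^r\to G_\Lambda$ such that $(q,y)\mapsto q\,e(y)$ identifies $P\times\mathbb G_a^r$ with an open subscheme $\Omega\subset G_\Lambda$. The coordinates $y$ have degree $1$. Let $E={}^\sigma e$ be the Frobenius twist of $e$.

**Lemma 1.** *Let $C$ be a $\mathbb Z$-graded $\Lambda$-algebra whose nonpositive part is a polynomial ring $C_0[t]$, with $\deg t=-1$ and $tC_1\subset\operatorname{rad}C_0$. Multiplication identifies $P(C_0)\times C_1^r$ with the group $G(C)^{\mathbb G_m}$ of graded homomorphisms $\mathcal O\to C$.*

*Proof.* The ideal $\mathfrak b$ of the reduced complement of $\Omega$ is homogeneous. Since $P\subset\Omega$, it contains an element $b\in1+\sum_{n>0}\mathcal O_{-n}\mathcal O_n$. A graded homomorphism sends $b$ into $1+tC_1$, so it factors through $\Omega$. Finally, $\mathcal O(P)$ lies in degrees $\le0$, so setting $t=1$ identifies the graded points of $P$ with $P(C_0)$. ∎

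A **frame** $(S,I,\sigma,\dot\sigma,\theta)$ consists of:

* a $\Lambda$-algebra $S$, an ideal $I\subset\operatorname{rad}S$ and an element $\theta\in S$;
* a ring endomorphism $\sigma$ extending the Frobenius of $\Lambda$ and preserving $J:=(p,\theta)$;
* a $\sigma$-linear map $\dot\sigma:I\to S$ with $\sigma|_I=\theta\dot\sigma$.

It is *complete* if $S$ and $I$ are $J$-adically complete and $I\subset\sqrt J$. The conditions $\sigma J\subset J$ and $I\subset\sqrt J$ are automatic if $\sigma$ lifts Frobenius. Examples are PD frames, with $\dot\sigma=\sigma/p$, and the Witt frame $(W(R),VW(R),F,V^{-1},p)$.

A frame defines a graded ring $S_\bullet=\bigoplus S_n$, with componentwise multiplication:
$$S_n=\{(x,\theta^{-n}\sigma x):x\in S\}\quad(n\le0),\qquad S_n=\{(x,x')\in I\times S:\dot\sigma x=\theta^{n-1}x'\}\quad(n\ge1).$$
By Lemma 1, the first projection $S_\bullet\to S$ identifies $G(S_\bullet)^{\mathbb G_m}$ with
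$$H(S)=P(S)\,e(I^r)=\{g\in G(S):g\bmod I\in P(S/I)\}.$$
The second projection gives a homomorphism $\Phi:H(S)\to G(S)$. Explicitly, $\Phi(e(y))=E(\dot\sigma y)$, and $({}^\sigma a)(\Phi q)=\theta^n\sigma(a(q))$ for $q\in P(S)$, $a\in\mathcal O_{-n}$, $n\geq0$. Hence, for ideals $\mathfrak c\subset I$ and $\mathfrak c'\supset\dot\sigma(\mathfrak c)$, every $k\in G(\mathfrak c)$ satisfies
$$\Phi(k)\equiv E(\dot\sigma\,y(k))\pmod{\theta\mathfrak c'},\qquad\text{and so }\Phi(k)\in G(\mathfrak c').\tag{1}$$

The groupoid of **banal windows** is
$$\mathrm{Win}^0(S)=[G(S)/H(S)],\qquad U\cdot h=h^{-1}U\Phi(h).$$
For PD frames and prisms, $\mathrm{Win}$ denotes its stackification on the étale site of $S/(p,I)$. For PD frames this gives the windows of [BH, §5]. For Witt frames, étale stackification gives $\mathrm{Disp}$ [BH, §§2–3].

A **morphism** of frames is a pair $(f,u)$, with $f:S\to S'$ a $\Lambda$-algebra map and $u\in S'^\times$, such that
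$$f(I)\subset I',\qquad\sigma'f=f\sigma,\qquad\dot\sigma'f=u\,f\dot\sigma,\qquad f(\theta)=u\theta'.$$
With $c={}^\sigma\mu(u)$ we have $\Phi'(fh)=c^{-1}f(\Phi h)c$. So $U\mapsto f(U)c$ defines a functor on windows, compatible with composition.

Let $B=B(U)$ be the $r\times r$ matrix of $dy\circ\operatorname{Ad}(U)\circ dE$. Put $B_m=B\,\sigma(B)\cdots\sigma^{m-1}(B)$ and $B_0=1$. We call $U$ **(adjoint) nilpotent** if some $B_m$ vanishes modulo $J+I$; this is the condition of [BH]. In that case $B_{m+1}=B\sigma(B_m)$ vanishes modulo $J$.

Put $\Psi_U(h)=U\Phi(h)U^{-1}$. If $K\subset I$ is a $\dot\sigma$-stable ideal of square zero, then $G(K)=\operatorname{Lie}G\otimes K$, and (1) gives
$$\Psi_U^{m+1}\equiv\operatorname{Ad}(U)\circ dE\circ\sigma(B_m)\circ\dot\sigma^{m+1}\circ dy\pmod{JK}.\tag{2}$$

**Lemma 2.** *Let $S\to S'$ be a surjective morphism of frames, with $I$ henselian and $S/I=S'/I'$. Suppose its kernel $K$ is $p$-adically complete and every element of $K/pK$ is killed by a power of $\dot\sigma$. Then $\mathrm{Win}^0(S)\simeq\mathrm{Win}^0(S')$.*

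*Proof.* The maps on $G$ and on $H$ are surjective with kernel $G(K)$. So it suffices to show that $h\mapsto h^{-1}\Psi_U(h)$ is a bijection of $G(K)=\lim G(K/p^nK)$.

Fix $n$. The ideals $K_i=\{x\in K:\dot\sigma^ix\in p^nK\}$ increase to $K$. Since $G$ has finite type, each $h\in G(K)$ lies in some $G(K_i)$. By (1), $\Psi_U G(K_{i+1})\subset G(K_i)$. Thus $\Psi_U$ is continuous and $\Psi_U^m(h)\to1$. The equation $h^{-1}\Psi_U(h)=c^{-1}$ therefore has the unique solution $h=\lim_m\Psi_U^m(c)\cdots\Psi_U(c)\,c$. ∎

**Example 3.** Let $k\supset k_0$ be algebraically closed. Take $A=W(k)[\epsilon]/(\epsilon^2)$, $\mathfrak a=(p,\epsilon)$ and $\sigma(\epsilon)=p\epsilon$. Then $A\to W(k)$ is a morphism of PD frames for the same ring $k$, and $\dot\sigma$ is bijective on its kernel $K$. If $U\in G(A)$ is not nilpotent, (2) shows that the $\sigma$-linear map $\Psi_U$ on $G(K)$ is not nilpotent modulo $p$. So it has a nonzero fixed vector. Thus $\mathrm{Win}(A)\to\mathrm{Win}(W(k))$ fails to be faithful at every non-nilpotent window.

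## 3. Sheared displays

For $p$-nilpotent $R$, let $\hat W(R)\subset W(R)$ consist of the vectors whose entries are nilpotent and almost all zero. Define fpqc sheaves
$$Q=W/\hat W,\qquad Q^{\rm perf}=\lim(Q,F),\qquad{}^sW=W\times_QQ^{\rm perf}.$$
Call $R$ **good** if $R_{\rm red}$ is perfect. Adjoining $p$-power roots shows that every $R$ has a good faithfully flat extension. We use the following facts from [HL, §§1–2]; see also [D2] and [BMV].

**(S1)** Each ${}^sW(R)$ is a derived $p$-complete $\delta$-ring with Frobenius $F$. The $\delta$-map ${}^sW\to W$ is a surjection of sheaves whose kernel $\mathcal T$ has square zero.

**(S2)** For a suitable unit $u_0\in W(\mathbb Z_p)$, the map $\tilde V(x)=V(u_0x)$ lifts to an injection of ${}^sW(R)$ with image $\ker({}^sW(R)\to R)$. One has $x\tilde V(x')=\tilde V(F(x)x')$ and $F\tilde V=\tilde p$. Here $\tilde p=p$ for odd $p$, and $\tilde p=2-[4]$ for $p=2$. The element $\tilde p$ maps to $pu_0$ in $W$ and to $p$ in $Q^{\rm perf}$. If $pR=0$, then $\tilde VF=\tilde p=p$.

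**(S3)** If $R$ is good, then ${}^sW(R)\to R$ is surjective and there are exact sequences
$$0\to\hat W(R)\to{}^sW(R)\to Q^{\rm perf}(R)\to0,\qquad0\to Q^{\rm perf}(R)\xrightarrow{p}Q^{\rm perf}(R)\to R_{\rm red}\to0.$$

**(S4)** For a nilpotent ideal $N$, the kernel of ${}^sW(R)\to{}^sW(R/N)$ is $\hat W(N)$.

**(S5)** Let $R$ be a semiperfect $\mathbb F_p$-algebra, $R^\flat=\lim(R,\mathrm{Frob})$ and $\mathfrak j=\ker(R^\flat\to R)$. Then ${}^sW(R)=W(R^\flat)/\hat W(\mathfrak j)$. Here $\hat W(\mathfrak j)$ consists of the vectors whose entries lie in $\mathfrak j$ and tend to $0$ in the inverse limit topology.

Thus $({}^sW(R),\operatorname{im}\tilde V,F,\tilde V^{-1},\tilde p)$ is a frame. Its ideal lies in $\sqrt{(p)}$, so it is henselian. The frame maps to the Witt frame, with unit $u_0$. Define
$$Y=\mathrm{sDisp}=[G({}^sW)/H({}^sW)].$$
Its full subgroupoid of banal objects is $Y^0(R)=\mathrm{Win}^0({}^sW(R))$.

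**Proof of Theorem A(3).** By (S1) and smoothness, $G({}^sW)\to G(W)$ and $H({}^sW)\to H(W)$ are surjections of sheaves with kernel $G(\mathcal T)$. So it suffices to show that $1-\Psi_U$ is bijective on $G(\mathcal T(R))$ when $R$ is good and $U$ is nilpotent.

The group $\mathcal T(R)$ is derived $p$-complete and embeds in $Q^{\rm perf}(R)$. Hence it is torsion-free and $p$-adically complete, and $\tilde p$ acts on it as $p$. By (2), $\Psi_U$ is nilpotent modulo $p$. ∎

**Lemma 4.** *Let $C\to R\leftarrow C'$ be maps of good rings. Suppose $C'\to R$ is surjective, is surjective on nilradicals, and has henselian kernel. Then $C\times_RC'$ is good, the maps on $G({}^sW)$ and $H({}^sW)$ induced by $C'\to R$ are surjective, and*
$$Y^0(C\times_RC')\simeq Y^0(C)\times_{Y^0(R)}Y^0(C').$$

*Proof.* For a functor $M$ to abelian groups, consider
$$0\to M(C\times_RC')\to M(C)\oplus M(C')\to M(R)\to0.$$
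This is exact for the identity, for the nilradical and for $\hat W$. It is therefore exact for $(-)_{\rm red}$, so the fibre product is good. By (S3), the complex for ${}^sW$ becomes acyclic after $\otimes^L\mathbb F_p$. By derived Nakayama it is exact.

Similarly, ${}^sW(C')\to{}^sW(R)$ is surjective modulo $p$ by (S3), hence surjective. Its kernel is henselian, because it lies in the kernel of ${}^sW(C')\to C'\to R$. As a set-valued functor, $H({}^sW)\cong P({}^sW)\times({}^sW)^r$. So both $G({}^sW)$ and $H({}^sW)$ preserve the fibre product, and Hensel's lemma gives the surjectivity. Surjectivity on $H$ implies that the quotient groupoids form a 2-fibre product. ∎

**Lemma 5.** *If $N\subset R$ has square zero, an object of $Y(R)$ that is banal over $R/N$ is banal.*

*Proof.* Choose a good faithfully flat $R$-algebra $R'$ trivializing the underlying $H({}^sW)$-torsor. By Lemma 4, the given section over $R/N$ lifts over $R'$. The obstruction to descending the lift is a Čech cocycle with values in the functor
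$$R''\mapsto H({}^sW(R''))\cap G(\hat W(NR''))$$
on flat $R$-algebras, by (S4). Since $N^2=0$, the ideal $\hat W(NR'')$ has square zero and componentwise addition. So this functor is a direct sum of copies of $R''\mapsto N\otimes_RR''$. By faithfully flat descent the cocycle is a coboundary. ∎

## 4. From prisms to sheared Witt vectors

Let $R$ be a qrsp $\Lambda$-algebra. Choose a perfect prism $(A_0,(\theta))$ and a surjection $A_0/\theta\to R$. We use the following facts from [BS, §§7, 12], [ALB, §3.4] and [BMS, Theorem 8.14].

**(P1)** There is an initial prism $(\Delta_R,(\theta))$ equipped with a map $\iota:R\to\Delta_R/\theta$. It is a $\delta$-$A_0$-algebra.

**(P2)** The ideal $\mathcal N=\varphi^{-1}(\theta\Delta_R)$ is the kernel of a surjection $\pi:\Delta_R\to R$ with $\iota\pi=\varphi\bmod\theta$.

**(P3)** If $pR=0$, then $\Delta_R=A_{\rm cris}(R)$ is torsion-free, one can take $\theta=p$, and $\pi$ is the usual projection.

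So $(\Delta_R,\mathcal N,\varphi,\varphi/\theta,\theta)$ is a frame, functorial in $R$. Its $\Lambda$-structure is the unique lift along $\pi$. The maps below are automatically $\Lambda$-linear, since $\Lambda$ is étale over $\mathbb Z_p$.

We need one consequence of (P1).

> $(*)$ Let $C\subset\Delta_R$ be a derived $(p,\theta)$-complete $\delta$-$A_0$-subalgebra such that $\theta x\in C$ implies $x\in C$. Then $C=\Delta_R$.

Indeed, $(C,(\theta))$ is a prism, and $C/\theta\subset\Delta_R/\theta$ contains $\iota(R)$. By initiality the inclusion has a section.

**Lemma 6.** *For a good $p$-nilpotent $R$-algebra $R'$, there is at most one frame morphism $\Delta_R\to{}^sW(R')$ that is a $\delta$-map and lifts $R\to R'$.*

*Proof.* Let $\alpha,\beta$ be two such maps. They have the same projection to $W(R')$, since $W$ is the cofree $\delta$-ring. As $\varphi$ is bijective on $A_0$, their projections to $Q^{\rm perf}=\lim(Q,F)$ then agree on $A_0$.

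So $\alpha-\beta$ is an $A_0$-linear map of derived $(p,\theta)$-complete modules. It takes values in $\mathcal T(R')$, on which $\theta$ acts injectively, as a unit times $p$. By $(*)$ its kernel is $\Delta_R$. The unit $u$ is determined because $\dot\sigma(\varphi^{-1}\theta)=1$. ∎

**Proposition 7.** *If $R$ is $p$-torsion-free, such a morphism $\rho:\Delta_R\to{}^sW(R/p^m)$ exists for every $m$.*

*Proof.* Put $S=\lim_m{}^sW(R/p^m)$. The transition maps are surjective, so $S/\tilde VS=R$. The $\delta$-ring $S$ is derived $(p,\tilde p)$-complete. It embeds in $W(R)\times\lim_mQ^{\rm perf}(R/p^m)$, so $\tilde p$ is a nonzerodivisor. Also $\delta(\tilde p)$ is a unit, since its image in $R$ is a unit. Thus $(S,(\tilde p))$ is a prism.

The Frobenius induces a map $\bar F:R=S/\tilde VS\to S/\tilde p$. By (P1) there is a map of prisms $\rho:\Delta_R\to S$ with $\rho\iota=\bar F$. It satisfies $\rho(\theta)=u\tilde p$ for a unit $u$.

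Let $w:S\to R$ be the projection. We claim that $w\rho=\pi$. Modulo $\tilde p$ we have
$$\bar Fw\rho=F\rho=\rho\varphi=\rho\iota\pi=\bar F\pi.$$
Projecting to $R/p$ gives $w\rho(x)^p\equiv\pi(x)^p$. Since $A_0/p$ is perfect, the two maps $A_0\to R$ agree modulo $p$, and hence agree. The $\delta$-lifts $\Delta_R\to W(R)$ of $w\rho$ and $\pi$ therefore agree on $A_0$. Both send $\theta$ to a unit times $p$, which is a nonzerodivisor. Applying $(*)$ to their equalizer proves the claim.

It follows that $\rho(\mathcal N)\subset\tilde VS$. The identity $\tilde V^{-1}\rho=u\,\rho\dot\sigma$ holds after multiplication by $\tilde p$, so it holds. ∎

**Proposition 8.** *If $pR=0$, a morphism $\rho:A_{\rm cris}(R)\to{}^sW(R)$ as in Lemma 6 exists. It induces an equivalence $\mathrm{Win}^0(A_{\rm cris}(R))\simeq Y^0(R)$.*

*Proof.* Take $A_0=W(R^\flat)$. Let $D\subset A_0[1/p]$ be generated over $A_0$ by the elements $\gamma_m[x]=[x]^m/m!$ with $x\in\mathfrak j$ and $m\ge1$. Let $\mathfrak n\subset D$ be the ideal they generate. By (P3), $A_{\rm cris}(R)$ is the $p$-adic completion $\hat D$. We have
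$$\dot\sigma(\gamma_m[x])=\frac{(pm)!}{p\cdot m!}\,\gamma_{pm}[x],$$
and the coefficient has valuation $m-1$. So $\dot\sigma\mathfrak n\subset\mathfrak n$ and $\dot\sigma^2\mathfrak n\subset p\mathfrak n$. Also $(\gamma_m[x])^p\in p\mathfrak n$, so $\mathfrak n$ is a $\delta$-ideal.

*Construction.* The $\delta$-map $A_0\to{}^sW(R)$ of (S5) kills $A_0\cap\mathfrak n$. For the projection to $W(R)$, this holds because the divided power map $A_{\rm cris}(R)\to W(R)$ kills $\mathfrak n$. For the projection to $Q^{\rm perf}(R)$, it holds because that ring is torsion-free and each $[x]$ maps to zero.

We obtain a surjective $\delta$-map $D\to D/\mathfrak n\to{}^sW(R)$ with kernel $K_0=\mathfrak n+\hat W(\mathfrak j)$. It commutes with $\dot\sigma$ on $\ker(D\to R)=pA_0+\mathfrak n$, because $\tilde VF=p$. Since ${}^sW(R)$ is derived $p$-complete, derived completion gives an exact sequence
$$0\to\hat K_0\to\hat D\xrightarrow{\rho}{}^sW(R)\to0.$$
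Here the completions are classical, as $K_0$ and $D$ are torsion-free. Additive maps to derived complete groups extend uniquely to derived completions. So $\rho$ respects products, $\dot\sigma$, and $\delta$ (viewed as a ring map to $W_2$).

*Equivalence.* By Lemma 2, it suffices to show that every element of $\hat K_0/p=K_0/p$ is killed by a power of $\dot\sigma$. We have seen this for $\mathfrak n$. Let $\sum V^n[x_n]\in\hat W(\mathfrak j)$. For all $n\ge n_0$, with $n_0\geq1$ large, we have $x_n^{1/p}\in\mathfrak j$. Therefore
$$\sum_{n\ge n_0}V^n[x_n]=p\sum_{n\ge n_0}V^{n-1}[x_n^{1/p}]\in p\hat W(\mathfrak j).$$
Each of the finitely many other terms satisfies $\dot\sigma^nV^n[x_n]=[x_n]\in\mathfrak n$. ∎

## 5. The untruncated comparison

By definition [GM], $\mathrm{BT}_n(R)$ classifies $G$-torsors of type $\mu$ on $R^{\rm syn}\otimes^L\mathbb Z/p^n$. The type is tested on $B\mathbb G_m$ over the geometric points of $R$. (Their cocharacter is the inverse of ours.) Put $X=\mathrm{BT}_\infty=\lim\mathrm{BT}_n$. We use two facts from [GM].

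**(G1)** Each $\mathrm{BT}_n$ is a quasi-compact smooth $p$-adic formal Artin stack over $\Lambda$ with affine diagonal. The maps $\mathrm{BT}_{n+1}\to\mathrm{BT}_n$ are smooth and surjective. In particular these stacks and $X$ satisfy fpqc descent.

**(G2)** For qrsp $R$ one has $X(R)=\mathrm{Win}(\Delta_R)$, naturally in $R$ and $(G,\mu)$. This expresses that $R^{\rm syn}$ is glued from the Rees stack of the Nygaard filtration; see also [I].

### Step 1: an atlas

Choose inductively smooth affine formal schemes $\mathcal U_n$ with smooth surjections
$$\mathcal U_1\to\mathrm{BT}_1,\qquad\mathcal U_{n+1}\to\mathcal U_n\times_{\mathrm{BT}_n}\mathrm{BT}_{n+1}.$$
Put $\mathcal U=\lim\mathcal U_n$. For $x\in X(R)$, the fibre
$$\mathcal U_x=\mathcal U\times_X\operatorname{Spf}R=\lim_n\,\mathcal U_n\times_{\mathrm{BT}_n}\operatorname{Spf}R$$
is the limit of a tower of smooth affine surjections over $\operatorname{Spf}R$. In particular $\mathcal U\to X$ is an fpqc cover.

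### Step 2: the morphism $\Theta:X\to Y$

Let $\mathcal Q$ be the category of quasisyntomic $\Lambda$-algebras that are $p$-torsion-free or killed by $p$. It is closed under quasisyntomic covers, and its qrsp objects form a basis [BMS, §4].

For qrsp $R\in\mathcal Q$, (G2) and Propositions 7 and 8 give a functor $X(R)\to Y(R)$. It is natural in $R$ by Lemma 6. By descent it extends to all of $\mathcal Q$.

The Čech nerve of $\mathcal U\to X$ consists of formal spectra of completed ind-smooth $\Lambda$-algebras, which lie in $\mathcal Q$. Applying our functor to the tautological objects gives a descent datum, hence a morphism $\Theta:X\to Y$.

For $R\in\mathcal Q$ and $x\in X(R)$, the Čech nerve of $\mathcal U_x\to\operatorname{Spf}R$ also lies in $\mathcal Q$. So $\Theta$ restricts to the given functor on $\mathcal Q$. It is the unique such extension, up to unique isomorphism. In particular it is natural in $(G,\mu)$.

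### Step 3: $\Theta$ is an isomorphism in characteristic $p$

In this step all rings are $k_0$-algebras. Call $R$ **closed** if every faithfully flat syntomic $R$-algebra admits a retraction to $R$. A closed ring is semiperfect, and its étale covers split.

Call $C\to R$ a **lifting map** if, for every syntomic $C$-algebra $C'$, every $C$-algebra map $C'\to R$ lifts to a $C$-algebra map $C'\to C$. Testing on $C[x]$, on $C[x]/(x^n)$ and on étale algebras shows that a lifting map is surjective, is surjective on nilradicals, and has henselian kernel. Lifting maps are stable under pullback. If $R$ is closed, then so is $C$, and hence so is $C\times_RC$.

Every $R$ receives a lifting map from a quasisyntomic ring. To see this, start with $C_0=k_0$. Let $C_{i+1}$ be the tensor product over $C_i$ of all syntomic $C_i$-algebras equipped with a map to $R$, taken up to isomorphism. Then $C=\operatorname{colim}C_i$ works, since syntomic algebras descend to a finite stage. The same construction with faithfully flat syntomic algebras, starting from $R$, gives a closed faithfully flat extension of $R$.

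It therefore suffices to prove that $\Theta$ induces $X(R)\simeq Y^0(R)$ for every closed $R$. Choose $C\to R$ as above. Then $C$ is closed and qrsp, so all windows over $\Delta_C$ are banal. By Proposition 8,
$$\Theta:X(C)\xrightarrow{\sim}Y^0(C).\tag{3}$$

The functor $X(C)\to X(R)$ is essentially surjective. Indeed, an object lifts to $\mathcal U(R)$ because $R$ is closed, and then to $\mathcal U(C)$ by the lifting property. In particular $\Theta$ maps $X(R)$ into $Y^0(R)$.

Put $C_2=C\times_RC$. We claim that
$$X(C_2)\simeq X(C)\times_{X(R)}X(C).\tag{4}$$
Full faithfulness holds because the Isom functors of $X$ are affine. Given a triple $(x,x',\alpha)$, lift $x$ to $v\in\mathcal U(C)$. Then $(v_R,\alpha)$ is an $R$-point of $\mathcal U_{x'}$, and it lifts to a $C$-point $v'$. The point $(v,v')\in\mathcal U(C_2)$ induces the triple. This proves (4). Lemma 4 gives the same formula for $Y^0$.

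We now prove three assertions in turn, each for all closed rings.

*Essential surjectivity.* By Lemma 4, objects of $Y^0(R)$ lift to $Y^0(C)$. Apply (3).

*Fullness.* Let $x,x'\in X(C)$ and $\beta:\Theta x_R\to\Theta x'_R$. By essential surjectivity for $C_2$, the triple $(\Theta x,\Theta x',\beta)$ is isomorphic to the image of a triple $(z,z',\alpha)$. By (3) we may take $z=x$ and $z'=x'$, with the isomorphism equal to the identity on both. Then $\beta=\Theta\alpha$.

*Faithfulness.* Let $\alpha,\alpha':x_R\to x'_R$ have the same image. Then $(\mathrm{id},\mathrm{id})$ is an isomorphism between the images of $(x,x',\alpha)$ and $(x,x',\alpha')$. By fullness for $C_2$ it lifts, and by (3) the lift is $(\mathrm{id},\mathrm{id})$. So $\alpha=\alpha'$.

### Step 4: mixed characteristic

Let $X^0(R)\subset X(R)$ be the full subgroupoid of objects with banal image. Locally, every ring is good and every object of $Y$ is banal. So it suffices to prove $X^0(R)\simeq Y^0(R)$ for good $R$.

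We induct on $m$ with $p^mR=0$. Step 3 is the case $m=1$. For $m\ge2$, put $N=p^{m-1}R$, $\bar R=R/N$ and $R_1=R/p$. Since $N^2=pN=0$, there is an isomorphism
$$R\times_{\bar R}R\cong R\times_{R_1}(R_1\oplus N)\tag{5}$$
compatible with the first projections.

The functor $Y^0$ preserves both fibre products by Lemma 4. So does $X$, by (G1) and the Rim–Schlessinger property of Artin stacks. So does $X^0$, by Lemma 5.

Let $Z$ be $X^0$ or $Y^0$, and let $z\in Z(R)$. Taking fibres over $z$ in (5) identifies
$$\text{the fibre of }Z(R)\to Z(\bar R)\text{ over }z_{\bar R}\quad\text{with}\quad\text{the fibre of }Z(R_1\oplus N)\to Z(R_1)\text{ over }z_{R_1}.$$
These identifications commute with $\Theta$. On the right, $\Theta$ is an equivalence by Step 3.

Every object of $X^0(\bar R)$ lifts to $X^0(R)$, by the smoothness in (G1) and Lemma 5. So $\Theta$ is an equivalence on all fibres over $X^0(\bar R)$. It is an equivalence on $X^0(\bar R)$ by induction, hence also on $X^0(R)$.

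This proves $\mathrm{BT}_\infty\simeq\mathrm{sDisp}$, and (G2) gives the equivalence in Theorem A(1). If $pR=0$, the composite $A_{\rm cris}(R)\to{}^sW(R)\to W(R)$ is the $\delta$-lift of the projection to $R$. This is the map that defines the functor of [BH]. ∎

## 6. Finite level

For $S={}^sW(R)$, the two projections $S_\bullet\to S$ induce homomorphisms
$$G(S_\bullet/^Lp^n)^{\mathbb G_m}\rightrightarrows G(S/^Lp^n),$$
where $/^L$ denotes the derived quotient. Following Drinfeld, $\mathrm{sDisp}_n$ is the fpqc sheafification of the quotient by the resulting twisted conjugation. A priori it is a 2-stack. We reduce to level $\infty$ by changing the group.

On animated rings, the functor $C\mapsto\operatorname{fib}(G(C)\to G(C/^Lp^n))$ is represented by the $n$-th congruence group scheme $G^{(n)}$. Indeed, locally on $G$ the unit section is cut out by a regular sequence $(x_i)$, and the fibre is obtained by adjoining variables $z_i$ with $p^nz_i=x_i$. The group $G^{(n)}$ is smooth and affine, and its special fibre is a vector group.

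Hence the Čech nerve of $G(C)\to G(C/^Lp^n)$ is $G_{[\bullet]}(C)$, where
$$G_{[j]}=(G^{(n)})^j\rtimes G.$$
Equip $G_{[j]}$ with the cocharacter induced by $\mu$. Its generic fibre is $G_{\mathbb Q_p}^{j+1}$ with the diagonal cocharacter, so its weights are $\ge-1$. By §5 we get an isomorphism of simplicial stacks
$$\mathrm{BT}_\infty^{G_{[\bullet]}}\simeq\mathrm{sDisp}^{G_{[\bullet]}}.\tag{6}$$

*The left side has colimit $\mathrm{BT}_n$.* For $p$-nilpotent $C$, the map $G(C)\to G(C/^Lp^n)$ is surjective on $\pi_0$. So a $G_{[j]}$-torsor on $R^{\rm syn}$ is the same as $j+1$ $G$-torsors with successive identifications modulo $p^n$.

Over an algebraically closed field of characteristic $p$, the kernel of $G_{[j]}\to G$ is smooth, connected and unipotent. So all cocharacters lifting $\mu$ are conjugate, and the type conditions correspond. The left side of (6) is therefore the Čech nerve of $\mathrm{BT}_\infty\to\mathrm{BT}_n$. This map is an fpqc epimorphism by Step 1 of §5.

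*The right side has colimit $\mathrm{sDisp}_n$.* Consider the maps
$$G(S)\to G(S/^Lp^n),\qquad G(S_\bullet)^{\mathbb G_m}\to G(S_\bullet/^Lp^n)^{\mathbb G_m}.$$
By smoothness, $\pi_0$ of each target is computed with the underived quotient. So both maps are surjective on $\pi_0$, by Hensel's lemma and Lemma 1. Their targets are thus the geometric realizations of their Čech nerves, $G_{[\bullet]}(S)$ and $G_{[\bullet]}(S_\bullet)^{\mathbb G_m}$. Realization commutes with finite products and with colimits, hence with quotients by group actions and with sheafification.

Taking colimits in (6) gives $\mathrm{BT}_n\simeq\mathrm{sDisp}_n$. This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

After rescaling $\dot\sigma'$ and $\theta'$, we may assume $u=1$.

### The injective case

Suppose $S\subset S'$. Then $I=S\cap I'$ and $S'=S+I'$. Call a subring $S\subset T\subset S'$ *admissible* if $I_T=T\cap I'$ satisfies $\dot\sigma I_T\subset T$ and $1+I_T\subset T^\times$. Such a ring $T=S+I_T$ is a frame. The map $J^n\to J^nT/J^nI_T$ is surjective with kernel contained in $I$. So Hensel's lemma gives
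$$G(J^nT)=G(J^nI_T)\,G(J^n)\qquad(n\ge0).\tag{7}$$

Fix a nilpotent $U\in G(S)$, put $B=B(U)$, and choose $l\geq1$ with $B_l\equiv0\bmod J$. Let $\Sigma=\{g\in G(S):B(g)\equiv B\bmod J\}$.

For $m=n(l+1)+i$ with $0\le i\le l$, let $Z_m$ be the set of $k\in G(J^nI_T)$ such that
$$\Phi(k)\equiv E(\sigma(B_i)v)\pmod{J^{n+1}T}\quad\text{for some }v\in(J^nT)^r.$$
By (1), $Z_{n(l+1)}=G(J^nI_T)$.

**Claim.** *For $g\in\Sigma$ and $k\in Z_m$, one can write $g\Phi(k)=k'g'$ with $k'\in Z_{m+1}$ and $g'\in\Sigma\cap gG(J^n)$.*

Write $v=w+s$ with $w\in(J^nI_T)^r$ and $s\in(J^n)^r$. By (7),
$$\Phi(k)=E(\sigma(B_i)w)\,a\,b\,E(\sigma(B_i)s),\qquad a\in G(J^{n+1}I_T),\quad b\in G(J^{n+1}).$$
Put $k'=gE(\sigma(B_i)w)\,a\,g^{-1}$ and $g'=g\,b\,E(\sigma(B_i)s)$. Since the image of $E$ is commutative, $g'\in\Sigma$. If $i=l$, then $k'\in G(J^{n+1}I_T)=Z_{m+1}$.

If $i<l$, put $\mathfrak c=J^{n+1}I_T+J^nI_T^2$. Linearizing gives $y(k')\equiv B\sigma(B_i)w=B_{i+1}w\bmod\mathfrak c$. The identity $\dot\sigma(xx')=\theta\dot\sigma(x)\dot\sigma(x')$ shows that $\dot\sigma\mathfrak c\subset J^{n+1}T$. So (1) gives
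$$\Phi(k')\equiv E(\sigma(B_{i+1})\dot\sigma w)\pmod{J^{n+1}T}.$$
This proves the Claim.

*Essential surjectivity.* Take $T=S'$. By (7), write a nilpotent $U'\in G(S')$ as $k_0g_0$ with $k_0\in G(I')$ and $g_0\in G(S)$. Then $U=g_0$ is nilpotent. The Claim gives $k_m\in Z_m$ and $g_m\in\Sigma$ with $g_m\Phi(k_m)=k_{m+1}g_{m+1}$. For $h_m=k_0\cdots k_{m-1}$ we get
$$h_m^{-1}U'\Phi(h_m)=k_mg_m.$$
By completeness, $h_m\to h\in G(I')$, $k_m\to1$ and $g_m\to g\in\Sigma$. Since $\Phi$ is continuous on $G(I')$ by (1), we have $U'\cdot h=g$.

*Full faithfulness.* Faithfulness is clear. Suppose $U\in G(S)$ is nilpotent and $U\cdot h\in G(S)$ for some $h\in H(S')$. By (7), $h\in kH(S)$ with $k\in G(I')$. Then $U\Phi(k)\in kG(S)$. Let $T$ be the smallest admissible ring with $k\in G(T)$.

We show by induction that $k\in Z_mG(I)$ for all $m$. If $k\in k_mG(I)$ with $k_m\in Z_m$, the Claim gives
$$kG(S)=U\Phi(k_m)G(S)=k_{m+1}G(S)$$
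for some $k_{m+1}\in Z_{m+1}$. Then $k_{m+1}^{-1}k\in G(S)\cap G(I')=G(I)$.

Taking $m=l+1$ gives $k\in G(S+JT)$. The ring $S+JT$ is admissible, with ideal $I+JI_T$. By minimality $T=S+JT$. Iterating, every $x\in T$ is the sum in $S'$ of a series $\sum s_n$ with $s_n\in J^n$. Since $S$ is complete and $S'$ is separated, $T=S$. So $h\in H(S)$.

### The general case

The image $\bar S$ of $S$ is a complete frame, and the injective case applies to $\bar S\subset S'$. The kernel $K\subset I$ of $S\to\bar S$ is closed. It is therefore $J$-adically complete, as $J$ is finitely generated.

Thus $S_2=S\times_{\bar S}S=S\oplus K$ is a complete frame. (If $x\in K$ and $x^n\in J$, then $(0,x)^{n+1}\in JS_2$.) By Hensel's lemma, $S\to\bar S$ induces surjections on $G$ and $H$. So it is essentially surjective on nilpotent windows, and
$$\mathrm{Win}^0(S_2)\simeq\mathrm{Win}^0(S)\times_{\mathrm{Win}^0(\bar S)}\mathrm{Win}^0(S).$$
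By the injective case, the diagonal $S\to S_2$ is an equivalence on nilpotent windows. A functor of groupoids whose diagonal is an equivalence is fully faithful. This proves the first assertion.

### Comparison with displays

For $p$-complete $R$, the Witt frame is complete [Z2, Proposition 3]. In both cases below, let $f:A\to W(R)$ be the $\delta$-lift of $A\to R$.

Let $(A,\mathfrak a,\sigma)$ be a PD frame, $R=A/\mathfrak a$, and let $\lambda:A\to W(A)$ be the Cartier map. For $x\in\mathfrak a$, the vector $\lambda(x)-V\lambda(\sigma(x)/p)$ has ghost components $(x,0,0,\dots)$. It lies in $W(\mathfrak a)$ by Zink's logarithmic coordinates. So $(f,1)$ is a morphism of complete frames.

Let $(A,(\xi))$ be a bounded prism and $R=A/\xi$. It is a complete frame with $I=(\xi)$, $\dot\sigma(\xi a)=\varphi(a)$ and $\theta=\varphi(\xi)$, and $R$ is $p$-complete [BS, §3]. Write $f(\xi)=V(u)$. The image of $u$ in $R$ is $\delta(\xi)$, so $u$ is a unit. Then $V^{-1}f(\xi a)=u\,f(\varphi a)$ and $f(\theta)=up$. So $(f,u)$ is a morphism.

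Both constructions commute with completed étale localization. Applying the first assertion and stackifying gives $\mathrm{Win}(A)^{\rm nil}\simeq\mathrm{Disp}(R)^{\rm nil}$. ∎
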